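\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\Hy}{\mathbb{H}^{n+1}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title{\textbf{Convergence of the fractional Yamabe flow\\ on Poincar\'e--Einstein manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for $0<\sigma<1$ the fractional Yamabe flow converges smoothly, from every initial metric and in every dimension $n\ge2$, on the conformal infinity of an asymptotically hyperbolic manifold with $\Ric\ge -ng_+$ and the usual spectral condition. No positive mass hypothesis is made. The same method gives the sign and the rigidity in the positive mass conjecture of Kim, Musso and Wei. Finally, we show that neither the Ricci bound nor the spectral condition can be dropped, and that for every $\sigma\in(1,n/2)$ the flow can become singular in finite time on the round sphere.
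\end{abstract}

\section{Introduction}

Hamilton's Yamabe flow deforms a metric on a closed manifold, within its conformal class, towards constant scalar curvature. Its convergence was proved in increasing generality in \cite{Y,SS,B05,B07}, and the general case rests on the positive mass theorem. We study the nonlocal version of this flow.

Let $X^{n+1}$, $n\ge2$, be the interior of a compact connected manifold $\overline X$ with boundary $M$. Let $g_+$ be an asymptotically hyperbolic metric on $X$ with a smooth conformal compactification. Each metric $g_0$ in the conformal infinity determines a defining function $\rho$ with $g_+=\rho^{-2}(d\rho^2+g_\rho)$ near $M$. We call $g_+$ Poincar\'e--Einstein if $\Ric_{g_+}=-ng_+$. Put
\[
a=\frac{n-2\sigma}2,\quad s=\frac{n+2\sigma}2,\quad N=\frac sa,\quad q=N+1=\frac{2n}{n-2\sigma},\quad \theta=\frac{2\sigma}n=1-\frac2q .
\]
Graham and Zworski \cite{GZ} constructed conformally covariant operators $P=P^{g_0}_\sigma$ of order $2\sigma$ on $M$. Except in Theorem \ref{thm:sharp} and its proof, we work under the standard assumptions (see \cite{CG,GQ})
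\be\label{H}\tag{H}
0<\sigma<1,\qquad \lambda_1(-\Delta_{g_+})>\frac{n^2}4-\sigma^2,\qquad \mathrm{tr}_{g_0}\pa_\rho g_\rho|_{\rho=0}=0\ \text{ if }\sigma\ge\tfrac12,
\ee
where $\lambda_1$ is the bottom of the spectrum. The last condition is automatic for Poincar\'e--Einstein metrics.

The $\sigma$-curvature of $g=u^{2/a}g_0$ is $R=u^{-N}Pu$, and we write $r$ for its average with respect to $g$. The fractional Yamabe flow is $\pa_tg=-(R-r)g$. After multiplying time by a constant, it reads
\be\label{flow}
\pa_tu^N=-Pu+r\,u^N\quad\text{on }M,\qquad u>0 .
\ee

Jin and Xiong \cite{JX} introduced this flow. Using moving planes, they proved that it converges from every initial metric when $X=\Hy$, $M=\Sn$ and $0<\sigma<1$. Daskalopoulos, Sire and V\'azquez \cite{DSV} treated locally conformally flat manifolds of positive Yamabe type, for initial metrics of nonnegative $\sigma$-curvature. On general Poincar\'e--Einstein manifolds, convergence was obtained by Chan, Sire and Sun \cite{CSS} under an energy bound, and by An, Chan and Ho \cite{ACH} for all energies. Both papers assume a fractional positive mass conjecture, which goes back to \cite{KMW}, and both leave the smoothness of the flow open. For $\sigma=1/2$ see also \cite{Al}.

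Our main result needs no such assumption.

\begin{thm}\label{thm:main}
Assume \eqref{H}. For every smooth initial metric $g(0)\in[g_0]$, the fractional Yamabe flow has a unique smooth solution for $0\le t<\infty$. Suppose in addition that
\be\label{ric}
\Ric_{g_+}\ge-n\,g_+,
\ee
or that $P$ is not positive definite. Then there is a smooth metric $g_\infty\in[g_0]$ of constant $\sigma$-curvature such that
\[
\lim_{t\to\infty}\|g(t)-g_\infty\|_{C^l(M)}=0\quad\text{for every }l .
\]
\end{thm}

By Lee \cite{Lee}, $\lambda_1=n^2/4$ on a Poincar\'e--Einstein manifold whose conformal infinity has nonnegative Yamabe type. This gives the following statement, which contains \cite[Theorem 1.1]{JX}.

\begin{cor}
On the conformal infinity of a Poincar\'e--Einstein manifold, of nonnegative Yamabe type, the flow converges smoothly for every $\sigma\in(0,1)$ and every initial metric.
\end{cor}

The positive mass conjecture \cite[Conjecture 1.6]{KMW} concerns the constant term in the expansion of the Green function $G$ of $P$, when $M$ is locally conformally flat or $n=2$. Mayer and Ndiaye \cite{MN} established the expansion for $\sigma\neq1/2$. The sign of the constant is stated as open in \cite{ACH,ALW}. We do not need it for Theorem \ref{thm:main}, but our construction determines it. Let $c_{n,\sigma}|y|^{2\sigma-n}$ be the fundamental solution of $(-\Delta)^\sigma$ on $\R^n$.

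\begin{thm}\label{thm:mass}
Let $g_+$ be Poincar\'e--Einstein, assume \eqref{H}, and let $P$ be positive definite. Suppose that $g_0$ is flat near $x\in M$, with Euclidean coordinates $y$ centered at $x$. Then
\[
A(x):=\liminf_{y\to0}\big(G(x,y)-c_{n,\sigma}|y|^{2\sigma-n}\big)\ge0,
\]
and $A(x)>0$ unless $(X,g_+)$ is isometric to $\Hy$.
\end{thm}

One may ask whether Theorem \ref{thm:main} holds in the whole range $0<\sigma<n/2$, a case left open in \cite{CSS}, or without its two hypotheses on $g_+$. It does not.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[(i)] For every $\sigma\in(1,n/2)$ there is a smooth metric in $[g_{\Sn}]$ from which the flow, with $X=\Hy$, has no global smooth solution.
\item[(ii)] There is a hyperbolic Poincar\'e--Einstein manifold with $n=4$ and $\lambda_1=3$ on which, for all but finitely many $\sigma\in(0,1)$, some smooth initial metric has no global smooth solution.
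\item[(iii)] For all $n\ge2$ and $\sigma\in(0,1)$ there are metrics $g_+$ on the ball, arbitrarily close to the hyperbolic one and satisfying \eqref{H}, for which some solution of \eqref{flow} is unbounded as $t\to\infty$.
\end{itemize}
\end{thm}

Together with \cite{JX} and \cite{Y}, part (i) shows that on the sphere the flow converges from every initial metric if and only if $\sigma\le1$.

\begin{rem}
We do not know whether \eqref{ric} can be weakened to a lower bound on the scalar curvature. As in \cite{GZ,WZ}, the compactification is assumed smooth. Thus we do not treat the logarithmic terms which Einstein metrics may have for even $n\ge4$.
\end{rem}

The proof of Theorem \ref{thm:main} follows the scheme of Brendle \cite{B05}, which reduces convergence to a \L ojasiewicz inequality along concentrating sequences. The difference lies in the test functions. Instead of gluing a bubble to a Green function, we take the boundary values $U_p$ of a radial eigenfunction of $\Hy$ composed with the distance from a point $p\in X$. This composition is due to Wang and Zhou \cite{WZ}, following \cite{DJ,LQS}. They showed that it is a subsolution in $X$ and used it to bound the fractional Yamabe constant by the relative volume. We observe that $U_p$ satisfies the inequality $PU_p\le U_p^N$ on $M$, and that it becomes a standard bubble as $p\to M$. This inequality bounds the energy of an arbitrary sum of the $U_p$, with no expansion and no interaction estimate.

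Section \ref{sec:max} collects the maximum principle and its consequences for $P$. The functions $U_p$ are constructed in Section \ref{sec:sub}, and the \L ojasiewicz inequality is proved in Section \ref{sec:loj}. Sections \ref{sec:flow}, \ref{sec:mass} and \ref{sec:sharp} contain the proofs of Theorems \ref{thm:main}, \ref{thm:mass} and \ref{thm:sharp}. Appendix \ref{app} gives the version of Simon's inequality that we use.

\section{A maximum principle and the kernel of $P$}\label{sec:max}

Integrals and $L^p$ norms on $M$ refer to $g_0$. We write $d=\min(1,\mathrm{dist}_{g_0})$, $d_+=\mathrm{dist}_{g_+}$, $L=-\Delta_{g_+}-as$ and $Q=P1$.

We use the following facts from \cite{MM,JS,GZ}; see also \cite{CG}. For $f\in C^\infty(M)$ there is a unique solution $\E f$ of $L\E f=0$ of the form
\be\label{ext}
\E f=\rho^aF+\rho^sH,\qquad F,H\in C^\infty(\overline X),\quad F|_M=f,
\ee
with $F=f+O(\rho^2)$ if $\sigma\ge1/2$. By definition $Pf=d_\sigma H|_M$, where $d_\sigma=2^{2\sigma}\Gamma(\sigma)/\Gamma(-\sigma)<0$. The operator $P$ is a self-adjoint classical pseudodifferential operator with principal symbol $|\xi|^{2\sigma}$. Off the diagonal its kernel is $-K$, where $K$ is a positive multiple of the boundary value of $(\rho(p)\rho(p'))^{-s}\mathcal G(p,p')$, and $\mathcal G>0$ is the kernel of $L^{-1}$.

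We need Green's formula in the following form. Let $W$ be locally Lipschitz in $X$, and let $\omega=-LW$ be a nonnegative measure. Suppose that, uniformly as $\rho\to0$,
\[
\rho^{-a}W\to w_0,\qquad \tfrac{d_\sigma}{2\sigma}\,\rho^{1-2\sigma}\pa_\rho(\rho^{-a}W)\to w_1 .
\]
Then for smooth $f\ge0$,
\be\label{green}
\int_M(f\,w_1-w_0\,Pf)=\frac{|d_\sigma|}{2\sigma}\int_X\E f\,d\omega .
\ee
Indeed, for a cut-off $\eta(\rho)$ we have $\int\eta\,\E f\,d\omega=\int\nabla\eta\cdot(W\nabla\E f-\E f\,\nabla W)$. Let $\eta\uparrow1$, using $\E f\ge0$, which is part of the next lemma.

\begin{lem}\label{lem:mp}
Let $LW\ge0$ in an open set $\Omega\subset X$, with $W\ge0$ on $\pa\Omega\cap X$ and $W\ge-C\rho^s$. Then $W\ge0$ in $\Omega$. In particular $\E f\ge0$ if $f\ge0$.
\end{lem}

\begin{proof}
Since $2s>n$, we have $W_-\in L^2(\Omega)$. Testing with $\eta^2W_-$ gives
\[
(\lambda_1-as)\int_\Omega\eta^2W_-^2\le\int_\Omega|\nabla\eta|^2W_-^2 .
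\]
Let $\eta\uparrow1$ with $|\nabla\eta|\to0$ uniformly, and note that $as=n^2/4-\sigma^2<\lambda_1$.
\end{proof}

\begin{lem}\label{lem:K}
We have $C^{-1}\le d^{n+2\sigma}K\le C$, and as $d\to0$ this quantity tends to the constant in the singular integral for $(-\Delta)^\sigma$. At a critical point $x$ of a smooth function $f$,
\be\label{point}
Pf(x)=Q(x)f(x)+\int_M(f(x)-f(y))K(x,y)\,dy .
\ee
For $f,h\in H^\sigma(M)$,
\be\label{form}
\int_MhPf=\int_MQfh+\frac12\iint K(x,y)(f(x)-f(y))(h(x)-h(y)) .
\ee
\end{lem}

\begin{proof}
The behavior near the diagonal is read off from the symbol. Since $L\rho^b=-(b-a)(b-s)\rho^b+O(\rho^{b+1})$, the function $\rho^s+\rho^{s+1/2}$ is a subsolution in a collar $\{\rho\le\rho_0\}$. Also $\mathcal G\ge c>0$ when both points lie on $\{\rho=\rho_0\}$. Lemma \ref{lem:mp}, applied in each variable in turn, gives $\mathcal G\ge c\rho(p)^s\rho(p')^s$ in the collar. Hence $K\ge c>0$.

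If $x$ is a critical point of $f$, then $f-f(x)$ is a limit in $C^\beta$, $2\sigma<\beta<2$, of functions vanishing near $x$. This gives \eqref{point}. Apply \eqref{point} to $(f-f(x))^2$, integrate in $x$ and polarize to get \eqref{form}.
\end{proof}

By \eqref{form} and \eqref{point}, the first eigenfunction of $P$ is smooth and positive. Using it as a conformal factor, we can arrange that $Q>0$, $Q\equiv0$ or $Q<0$. The first case occurs exactly when $P$ is positive definite.

\begin{lem}\label{lem:G}
If $P$ is positive definite, the kernel of $G=P^{-1}$ satisfies $c\le G\le Cd^{-2a}$ with $c>0$. Every nonnegative solution $u\in H^\sigma(M)$ of $Pu=u^N$ is either zero or smooth and positive.
\end{lem}

\begin{proof}
The upper bound holds because $G$ has order $-2\sigma$. For the lower bound we may assume $Q>0$. Let $h\ge0$ be smooth and $w=Gh$. At a minimum point of $w$, \eqref{point} gives first $w\ge0$, and then $\min w\ge c\int w$. Since $\int h=\int Qw\le C\int w$, we get $Gh\ge c\int h$.

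If $Pu=u^N$, write $u=G(bu)+G(u^N1_{\{u\le\Lambda\}})$ with $b=u^{N-1}1_{\{u>\Lambda\}}$. For $p\ge q$ and $\Lambda$ large, $w\mapsto G(bw)$ is a contraction on $L^q$ and on $L^p$, by the Hardy--Littlewood--Sobolev inequality. So $u\in L^p$ for all $p$, and $u$ is continuous. Moreover $u\ge c\int u^N$, and smoothness follows by ellipticity.
\end{proof}

\section{Subsolutions from the distance function}\label{sec:sub}

On the round sphere $P1=\Gamma(s)/\Gamma(a)=:\kappa^{N-1}$. Hence
\[
U(\xi)=\kappa\Big(\frac2{1+|\xi|^2}\Big)^a\quad\text{satisfies}\quad(-\Delta)^\sigma U=U^N,\qquad \Theta:=\int_{\R^n}U^q=\kappa^q|\Sn| .
\]
We identify a collar of $M$ in $X$ with $M\times(0,\rho_0]$, where $\rho_0$ is small. For $p=(x,\va)$ in the collar, put $\ell_p=d_+(p,\cdot)$ and $\phi_p=\ell_p+\log\rho$. The following estimate is close to those of \cite{DJ,LQS}, but we need its dependence on $p$.

\begin{lem}\label{lem:phi}
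Almost everywhere in $\{\rho<\va\}$ we have $|\nabla_y\phi_p|_{g_0}\le C/\va$ and $0\le\pa_\rho\phi_p\le C\rho/\va^2$.
\end{lem}

\begin{proof}
Let $\zeta+\zeta_0\,d\rho$ be the momentum of a unit speed geodesic in the collar, so that $\rho^2(\zeta_0^2+|\zeta|^2_{g_\rho})=1$. Hamilton's equations give
\[
\dot\rho=\rho^2\zeta_0,\qquad\dot\zeta_0=-\rho^{-1}+O(1)<0,\qquad\tfrac d{dt}|\zeta|_{g_\rho}^2=O(|\dot\rho|)\,|\zeta|_{g_\rho}^2 .
\]
Take a minimizing geodesic from $p$ to a point with $\rho<\va$. At the last time when $\rho=\va$, we have $\zeta_0\le0$ and $|\zeta|\le1/\va$. Afterwards $\rho$ decreases, so $|\zeta|\le C/\va$. If $\ell_p$ is differentiable at the endpoint, its differential is the momentum there. Thus $\nabla_y\phi_p=\zeta$ and $\rho\,\pa_\rho\phi_p=1-\sqrt{1-\rho^2|\zeta|^2}$.
\end{proof}

Therefore $\phi_p(\cdot,\rho)$ converges uniformly to a Lipschitz function $h_p$ as $\rho\to0$. We define
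\[
U_p=\kappa\,(2e^{-h_p})^a .
\]

\begin{prop}\label{prop:U}
Let $p=(x,\va)$ with $\va<\rho_0$.
\begin{itemize}
\item[(i)] We have $|\log U_p-\log U_{p'}|\le a\,d_+(p,p')$, and
\[
C^{-1}\le U_p(y)\Big(\frac{\va}{\va^2+d(x,y)^2}\Big)^{-a}\le C .
\]
\item[(ii)] As $\va\to0$, $\va^aU_p(\exp_x\va\xi)\to U(\xi)$ locally uniformly in $\xi$ and uniformly in $x$.
\item[(iii)] If \eqref{ric} holds, then, with the first inequality in the sense of distributions,
\be\label{key}
PU_p\le U_p^N\qquad\text{and}\qquad\int_MU_p^q\le\Theta .
\ee
\end{itemize}
\end{prop}

\begin{proof}
(i) The first claim is the triangle inequality. By Lemma \ref{lem:phi}, $h_p(y)=l+\log\va+O(1)$, where $l=d_+((x,\va),(y,\va))$. So it suffices to show that $l=2\log(1+d/\va)+O(1)$, with $d=d(x,y)$. For the upper bound, go up to the height $\min(\rho_0,\va+d)$, across, and down. For the lower bound, let $\bar\rho=\rho$ in the collar and $\bar\rho=\rho_0$ elsewhere. Since $\log\bar\rho$ is $1$-Lipschitz, $\bar\rho\le\va e^{\min(t,l-t)}$ along a minimizing geodesic. The length of this geodesic in the metric $\bar\rho^2g_+$ is thus at most $2\va e^{l/2}$, and it is at least $cd$.

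(ii) In the coordinates $(\xi,\tau)\mapsto(\exp_x\va\xi,\va\tau)$, the metric $g_+$ converges locally uniformly to $\tau^{-2}(d\tau^2+|d\xi|^2)$. Hence $\ell_p$ converges to the hyperbolic distance from $(0,1)$. By Lemma \ref{lem:phi},
\[
h_p(\exp_x\va\xi)-\log\va=\ell_p(\exp_x\va\xi,\va\tau)+\log\tau+O(\tau^2).
\]
Letting $\va\to0$ and then $\tau\to0$, we get the limit $\log(1+|\xi|^2)$.

(iii) Let $\Phi(\ell)>0$ be the extension \eqref{ext} to $\Hy$ of the constant $\kappa$ on $\Sn$, as a function of the distance $\ell$ from the origin. Then $(\sinh^n\!\ell\;\Phi')'=-as\sinh^n\!\ell\;\Phi$, so $\Phi'<0$. The defining function for the round metric is $\tau=2e^{-\ell}$. The equation has a regular singular point at $\tau=0$ and is even in $\tau$, so
\[
\Phi=\tau^aF_0(\tau^2)+\tau^sH_0(\tau^2),\qquad F_0(0)=\kappa,\quad d_\sigma H_0(0)=\kappa^N,
\]
with $F_0,H_0$ analytic near $0$.

As in \cite{WZ}, put $W_p=\Phi(\ell_p)$. By the Laplacian comparison theorem, $\Delta\ell_p\le n\coth\ell_p$ in the sense of distributions. Hence $\omega_p:=-LW_p\ge0$. Near $M$ we have, with $\tau=2\rho e^{-\phi_p}$,
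\[
\rho^{-a}W_p=(2e^{-\phi_p})^aF_0(\tau^2)+\rho^{2\sigma}(2e^{-\phi_p})^sH_0(\tau^2).
\]
Since $\pa_\rho\phi_p=O(\rho)$ and $\sigma<1$, formula \eqref{green} applies with $w_0=U_p$ and $w_1=U_p^N$. For smooth $f\ge0$ it gives
\be\label{defect}
\int_M(fU_p^N-U_pPf)=\frac{|d_\sigma|}{2\sigma}\int_X\E f\,d\omega_p\ge0 .
\ee

Finally, $\phi_p\to h_p$ uniformly and $dv_{g_+}=(1+O(\rho))\rho^{-n-1}d\rho\,dv_{g_0}$. So the ball $\{\ell_p<\ell\}$ has volume $(1+o(1))\,n^{-1}e^{n\ell}\int_Me^{-nh_p}$ as $\ell\to\infty$. By Bishop's theorem this is at most $|\Sn|\int_0^\ell\sinh^n$. Thus $\int_M(2e^{-h_p})^n\le|\Sn|$, which is the second inequality in \eqref{key}.
\end{proof}

\section{A \L ojasiewicz inequality along concentrating sequences}\label{sec:loj}

In this section we assume \eqref{ric} and $Q>0$. By \eqref{form}, $\|u\|=(\int uPu)^{1/2}$ is a norm on $H^\sigma(M)$. Let $\|\cdot\|_*$ be the dual norm, and
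\[
J(u)=\frac12\|u\|^2-\frac1q\int_M|u|^q .
\]

\begin{prop}\label{prop:loj}
Let $u_\nu\ge0$ be bounded in $H^\sigma(M)$, and suppose that $f_\nu=Pu_\nu-u_\nu^N$ satisfies $\|f_\nu\|_*\to0$. Then along a subsequence $J(u_\nu)$ has a limit $J_\infty$, and for some $\delta\in(0,1]$ and $C>0$,
\[
J(u_\nu)-J_\infty\le C\|f_\nu\|_*^{1+\delta}.
\]
\end{prop}

We pass to subsequences without comment.

\subsection{Decomposition into bubbles}

Let $p_\nu=(x_\nu,\va_\nu)$ with $\va_\nu\to0$, and put $T_\nu h(\xi)=\va_\nu^ah(\exp_{x_\nu}\va_\nu\xi)$. If $h_\nu$ is bounded in $H^\sigma(M)$, then $T_\nu h_\nu$ converges weakly in $H^\sigma_{loc}$ to some $\hat h\in\dot H^\sigma(\R^n)$. We call $\hat h$ the \emph{profile} of $h_\nu$ along $p_\nu$. By Lemma \ref{lem:K},
\be\label{blow}
\int_Mh_\nu\,P(T_\nu^{-1}\varphi)\to\langle\hat h,\varphi\rangle_{\dot H^\sigma}\qquad\text{for }\varphi\in C_c^\infty(\R^n).
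\ee
By \eqref{key}, $\|U_p\|^2\le\Theta$. By Proposition \ref{prop:U}, $U_{p_\nu}\rightharpoonup0$, and its profile along $p_\nu$ is $U$.

Two sequences $p_\nu$, $p'_\nu$ are \emph{separated} if
\[
\frac{\va_\nu}{\va'_\nu}+\frac{\va_\nu'}{\va_\nu}+\frac{d(x_\nu,x_\nu')^2}{\va_\nu\va_\nu'}\to\infty .
\]
In that case $U_{p'_\nu}$ and $(T'_\nu)^{-1}\varphi$ have zero profile along $p_\nu$, and $\int U_{p_\nu}^\beta U_{p'_\nu}^{q-\beta}\to0$ for $0<\beta<q$. Let $\hat h_k$ be the profiles of $h_\nu$ along pairwise separated sequences $p_{k,\nu}$. Testing with $\sum_kT_{k,\nu}^{-1}\varphi_k$ and using \eqref{blow}, we obtain
\be\label{bessel}
\sum_k\|\hat h_k\|^2_{\dot H^\sigma}\le\liminf_{\nu\to\infty}\|h_\nu\|^2 .
\ee
The next lemma is a form of Struwe's compactness theorem; compare \cite{FaG}.

\begin{lem}\label{lem:dec}
Let $u_\nu$ be as in Proposition \ref{prop:loj}. There are a solution $u_\infty\ge0$ of $Pu_\infty=u_\infty^N$ and pairwise separated sequences $p_{k,\nu}$, $1\le k\le m$, with $m\ge0$, such that
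\[
\Big\|u_\nu-u_\infty-\sum_{k=1}^mU_{p_{k,\nu}}\Big\|_q\to0,\qquad J(u_\nu)\to J_\infty=J(u_\infty)+\frac\theta2m\Theta .
\]
\end{lem}

\begin{proof}
Let $u_\infty$ be the weak limit of $u_\nu$. Suppose we have found $l\ge0$ pairwise separated sequences, along each of which $u_\nu$ has profile $U$. Then $h_\nu=u_\nu-u_\infty-\sum_{k\le l}U_{p_{k,\nu}}$ tends weakly to zero and has zero profile along them.

By G\'erard \cite{Ge}, a bounded sequence in $\dot H^\sigma(\R^n)$ tends to zero in $L^q$ if all its translated and dilated sequences tend weakly to zero. We apply this in charts, with a partition of unity. If $\|h_\nu\|_q\not\to0$, we find that $h_\nu$ has a nonzero profile $\hat h$ along some $p_\nu$. Here $\va_\nu\to0$ because $h_\nu\to0$ in $L^2$.

This sequence must be separated from the previous ones, so $\hat h$ is also the profile of $u_\nu$. By \eqref{blow}, it is a nonnegative solution of $(-\Delta)^\sigma\hat h=\hat h^N$. By the classification in \cite{CLO,Li}, it equals $U_{\xi,\lambda}:=\lambda^{-a}U((\cdot-\xi)/\lambda)$ for some $\xi,\lambda$. After moving $p_\nu$ a bounded distance we have $\hat h=U$. The process stops by \eqref{bessel}.

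Finally, $J(u_\nu)=\frac\theta2\int u_\nu^q+o(1)$ and $\int u_\nu^q\to\int u_\infty^q+m\Theta$.
\end{proof}

Since $U_p$ need not be differentiable in $p$, we adjust the parameters by a degree argument.

\begin{lem}\label{lem:coer}
Let $\bar u_\nu\in H^\sigma(M)$ converge uniformly to $u_\infty$. We can move the $p_{k,\nu}$ by distances tending to zero, and choose $\alpha_{k,\nu}\to1$, so that $w_\nu=u_\nu-\bar u_\nu-\sum_k\alpha_{k,\nu}U_{p_{k,\nu}}$ satisfies $\|w_\nu\|_q\to0$ and, for large $\nu$,
\be\label{coer}
\|w_\nu\|^2-N\int_Mu_\nu^{N-1}w_\nu^2\ge c\|w_\nu\|^2-C_0\|w_\nu\|_1^2 .
\ee
If $u_\infty=0$, one can take $C_0=0$.
\end{lem}

\begin{proof}
Let $Z_0,\dots,Z_{n+1}$ be the derivatives of $\alpha U_{\xi,\lambda}$ with respect to $(\alpha,\xi,\lambda)$ at $(1,0,1)$. On $\Sn$, the operator $P$ has the eigenvalue $\Gamma(s+j)/\Gamma(a+j)$ on spherical harmonics of degree $j$. By stereographic projection it follows that, with $\beta=(a+1)/(s+1)<1$,
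\be\label{gap}
N\int_{\R^n}U^{N-1}\hat w^2\le\beta\|\hat w\|_{\dot H^\sigma}^2
\ee
whenever $\int\hat w\,U^{N-1}Z_i=0$ for all $i$. Choose $\chi_i\in C_c^\infty(\R^n)$ close to $U^{N-1}Z_i$ in $L^{q/N}$. Then the matrix $(\int\chi_iZ_j)$ is invertible, and \eqref{gap} holds, with a slightly larger $\beta<1$, whenever all $\int\hat w\chi_i$ vanish.

For $(\alpha_k,\xi_k,\lambda_k)$ near $(1,0,1)$, put $p_k=(\exp_{x_{k,\nu}}\va_{k,\nu}\xi_k,\ \lambda_k\va_{k,\nu})$. Consider the map from these parameters to the numbers
\[
\int_{\R^n}\chi_i\,T_{k,\nu}\Big(u_\nu-\bar u_\nu-\sum_l\alpha_lU_{p_l}\Big),\qquad1\le k\le m,\quad0\le i\le n+1 .
\]
By Proposition \ref{prop:U}, this map is continuous and converges uniformly to $\big(\int\chi_i(U-\alpha_kU_{\xi_k,\lambda_k})\big)_{k,i}$. The limit is a local diffeomorphism which vanishes at the center. By degree theory the map has a zero for large $\nu$, and these zeros can be chosen to tend to the center. This defines $w_\nu$, and $\|w_\nu\|_q\to0$ by Proposition \ref{prop:U}(i).

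If \eqref{coer} fails for all choices of the constants, then along a subsequence $\tilde w_\nu=w_\nu/\|w_\nu\|$ satisfies $\liminf N\int u_\nu^{N-1}\tilde w_\nu^2\ge1$. If $u_\infty\ne0$, we also have $\|\tilde w_\nu\|_1\to0$. In either case $\int u_\infty^{N-1}\tilde w_\nu^2\to0$. By Lemma \ref{lem:dec} and separation,
\[
u_\nu^{N-1}-u_\infty^{N-1}-\sum_kU_{p_{k,\nu}}^{N-1}\to0\quad\text{in }L^{1/\theta}.
\]
The profiles $\hat w_k$ of $\tilde w_\nu$ are orthogonal to the $\chi_i$. So \eqref{gap} and \eqref{bessel} give
\[
N\int_Mu_\nu^{N-1}\tilde w_\nu^2\to N\sum_k\int_{\R^n}U^{N-1}\hat w_k^2\le\beta<1,
\]
a contradiction.
\end{proof}

\subsection{The energy estimate}

\begin{proof}[Proof of Proposition \ref{prop:loj}]
We drop the index $\nu$. If $u_\infty=0$, let $\bar u=0$. Otherwise $u_\infty$ is smooth and positive by Lemma \ref{lem:G}. In that case let $\chi(t)$ be the $N$-th power of the truncation of $t$ to the interval $I_0=[\frac12\min u_\infty,\,2\max u_\infty]$, and let
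\[
\bar u=G\chi(u).
\]
Since $\chi(u)$ is bounded and tends to $u_\infty^N$ in measure, $\bar u\to u_\infty$ uniformly. Apply Lemma \ref{lem:coer}, and write
\[
U_k=U_{p_k},\qquad B=\sum_k\alpha_kU_k,\qquad V=\bar u+B=u-w,\qquad\epsilon=\sum_k\va_k^a .
\]
By Proposition \ref{prop:U}(i), $U_k\ge c\va_k^a$ and $\int(B+B^N)\le C\epsilon$.

\medskip
\noindent\emph{Step 1: comparison of $u$ with $V$.} We have
\[
J(V)=J(u)-\int fw+\frac12\|w\|^2-\int\Big(\frac{V^q-u^q}q+u^Nw\Big).
\]
The last integrand is at most $\frac N2(u+|w|)^{N-1}w^2$. As $\|w\|_q\to0$, the last integral is at most $\frac N2\int u^{N-1}w^2+o(\|w\|^2)$. By \eqref{coer},
\be\label{step1}
J(u)\le J(V)+C\|f\|_*^2-c\|w\|^2+C_0\|w\|_1^2 .
\ee

\noindent\emph{Step 2: the energy of $V$.} If $u_\infty\ne0$, put $\bar R=\chi(u)/\bar u^N$, which lies between two positive constants. If $u_\infty=0$, put $\bar R=0$. In both cases $P\bar u=\bar R\bar u^N$. Let
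\[
D=\bar R^{1/\theta}\bar u^q+\sum_kU_k^q .
\]
Since $q\theta=N-1$, we have $D^\theta\ge\bar R\bar u^{N-1}$ and $D^\theta\ge U_k^{N-1}$ for each $k$. Hence \eqref{key} gives
\[
PV\le\bar R\bar u^N+\sum_k\alpha_kU_k^N\le VD^\theta-\Gamma,\qquad\Gamma:=\sum_k\alpha_kU_k(D^\theta-U_k^{N-1})\ge0 .
\]
Test this with $V\ge0$. By Young's inequality, $\frac12V^2D^\theta\le\frac1qV^q+\frac\theta2D$. Using \eqref{key} again, we get
\be\label{step2}
J(V)\le\frac\theta2\int\bar R^{1/\theta}\bar u^q+\frac\theta2m\Theta-\frac12\int V\Gamma .
\ee
If $u_\infty=0$, this gives $J(V)\le J_\infty$, and \eqref{step1} proves the proposition with $\delta=1$.

From now on $u_\infty>0$. Then $V\ge c$ and $D^\theta\ge c$, while $U_k\to0$ in measure. So $\int V\Gamma\ge c\epsilon$. Let $e=P\bar u-\bar u^N$. Then $\bar R=1+e/\bar u^N$, and Taylor's formula gives
\[
\frac\theta2\int\bar R^{1/\theta}\bar u^q\le\frac\theta2\int\bar u^q+\frac12\int e\bar u+C\|e\|_2^2=J(\bar u)+C\|e\|_2^2 .
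\]
Combining this with \eqref{step1}, \eqref{step2} and Lemma \ref{lem:simon}, we find $\delta\in(0,1]$ such that
\be\label{step3}
J(u)-J_\infty\le C\big(\|e\|_1^{1+\delta}+\|e\|_2^2+\|w\|_1^2+\|f\|_*^2\big)-c\big(\epsilon+\|w\|^2\big).
\ee

\noindent\emph{Step 3: the errors.} Let $\mu=\|u^N-\chi(u)\|_1$. On the set where $u\notin I_0$ we have $B+|w|\ge c$, and so $|u^N-\chi(u)|\le C(B+|w|)^N\le C(B^N+|w|^q)$. Therefore
\be\label{mu}
\mu\le C(\epsilon+\|w\|_q^q)\to0,\qquad\mu\le C(\epsilon+\|w\|^2).
\ee
Fix $1<\gamma<\min(2,q/2)$. By Lemma \ref{lem:G}, $G$ maps $L^1$ to $L^\gamma$. We have
\[
u-\bar u=Gf+G(u^N-\chi(u)),\qquad|e|=|\chi(u)-\chi(\bar u)|\le C\min(1,|u-\bar u|).
\]
It follows that
\[
\|e\|_1\le C(\|f\|_*+\mu),\qquad\|e\|_2^2\le C(\|f\|_*^2+\mu^\gamma),\qquad\|w\|_1\le C(\|f\|_*+\mu+\epsilon).
\]
Insert these into \eqref{step3}. The quantities $\mu$ and $\epsilon$ appear in the positive terms with exponents greater than $1$. By \eqref{mu}, these terms are absorbed by $-c(\epsilon+\|w\|^2)$, and the proposition follows.
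\end{proof}

\section{Existence and convergence of the flow}\label{sec:flow}

The flow \eqref{flow} preserves $\int u^q$, and we normalize this to be $1$. Then $r=\int uPu\ge-C$, and
\be\label{mono}
u_t=-\frac1N(R-r)u,\qquad r'=-\frac2NI,\qquad I(t):=\int_M(R-r)^2u^q .
\ee
In particular $r$ is bounded. The substitution
\be\label{unnorm}
v=e^{-\frac1N\int^tr}u,\qquad d\tau=e^{-\frac{N-1}N\int^tr}dt\qquad\text{turns \eqref{flow} into}\qquad\pa_\tau v^N=-Pv .
\ee

\subsection{Short time existence}

Equation \eqref{unnorm} is the quasilinear equation $v_\tau=-N^{-1}v^{1-N}Pv$. For $k$ large and $0<v\in H^{k+\sigma}(M)$, the operator $v^{1-N}P$ generates an analytic semigroup on $H^k$ with domain $H^{k+2\sigma}$, by G\aa rding's inequality. It therefore has maximal $L^2$ regularity, and it depends smoothly on $v$. By \cite{CL}, a smooth positive initial value gives a unique local solution in $H^1_\tau H^k\cap L^2_\tau H^{k+2\sigma}$. Regarding the equation as a linear one and raising $k$ in steps of $\sigma$, we see that this solution is smooth.

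\subsection{A priori estimates}

Let $u$ be a smooth solution of \eqref{flow} on $M\times[0,T)$, where $T\le\infty$. The proof of the next lemma uses a nonlinear maximum principle in the spirit of \cite{CV}.

\begin{lem}\label{lem:bounds}
If $T<\infty$, or if the family $\{u(t)^q\}$ is uniformly integrable, then $u$ is bounded. If $u$ is bounded, then it is bounded away from zero.
\end{lem}

\begin{proof}
Let $\Lambda=\max u(t)\ge c$. At a maximum point, \eqref{point} gives $\pa_tu^N\le C\Lambda^N$. This settles the case $T<\infty$.

Next let $\eta(\Lambda)=\sup_t\int_{\{u>\Lambda/2\}}u^q$, and suppose that it tends to zero as $\Lambda\to\infty$. The set $\{u>\Lambda/2\}$ has measure at most $2^q\eta\Lambda^{-q}$. So it covers at most half of the ball of radius $\varrho=(C\eta\Lambda^{-q})^{1/n}$ about the maximum point. At that point, \eqref{point} gives
\[
Pu\ge-C\Lambda+c\Lambda\varrho^{-2\sigma}=-C\Lambda+c\,\eta^{-\theta}\Lambda^N .
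\]
Hence $\max u$ decreases whenever it is large.

Finally, if $u\le\Lambda$, then $\int u\ge\Lambda^{-N}$. At a minimum point, \eqref{point} and $K\ge c$ give $\pa_tu^N\ge c\Lambda^{-N}-C(u+u^N)$. Hence $\min u$ increases whenever it is small.
\end{proof}

\begin{lem}\label{lem:smooth}
If $C^{-1}\le u\le C$ on $M\times[0,T)$, then $\sup_{t<T}\|u(t)\|_{C^l(M)}<\infty$ for every $l$.
\end{lem}

\begin{proof}
\emph{Step 1: $R$ is bounded in every $L^p$.} Let $\mathcal L\varphi=u^{-N}(P(u\varphi)-\varphi Pu)$. Then
\[
R_t=-\frac1N\mathcal LR+\frac{N-1}NR(R-r),
\]
and by \eqref{form},
\[
\int\psi\,\mathcal L\varphi\,u^q=\frac12\iint K\,u(x)u(y)(\varphi(x)-\varphi(y))(\psi(x)-\psi(y)).
\]
With $p_0=1/\theta>1$ and $p\ge p_0$, we compute
\be\label{Lp}
\frac d{dt}\int|R|^pu^q=-\frac pN\int|R|^{p-2}R\,\mathcal LR\,u^q+\frac{N-1}N(p-p_0)\int|R|^p(R-r)u^q .
\ee
We use the elementary inequality
\be\label{SV}
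(\alpha-\beta)(|\alpha|^{p-2}\alpha-|\beta|^{p-2}\beta)\ge\frac{4(p-1)}{p^2}\big(|\alpha|^{p/2}-|\beta|^{p/2}\big)^2 .
\ee
If $p<2$, we first smooth the function $|R|^{p-2}R$ and then apply Fatou's lemma. Thus the first term on the right of \eqref{Lp} is nonpositive. By the Sobolev inequality, it is also at most $-cY+C\int|R|^p$, where $Y=\||R|^{p/2}\|_q^2$. Taking $p=p_0$, we see that $\|R\|_{p_0}$ is bounded.

For $\Lambda\ge1$, H\"older's inequality gives
\[
\int|R|^{p+1}\le\|R1_{\{|R|>\Lambda\}}\|_{p_0}Y+C_\Lambda,\qquad\int|R|^p\le\Lambda^{-1}\int|R|^{p+1}+C_\Lambda .
\]
Therefore
\[
\Big(\frac d{dt}+1\Big)\int|R|^pu^q\le\Big(C(p-p_0+\Lambda^{-1})\|R1_{\{|R|>\Lambda\}}\|_{p_0}-c\Big)Y+C_\Lambda,
\]
where $c$ and $C$ are locally uniform in $p\ge p_0$ and do not depend on $\Lambda$. The bracket is negative if $p-p_0$ is small and $\Lambda$ is large. So $\|R\|_p$ is bounded for some $p>p_0$. It follows that $\|R1_{\{|R|>\Lambda\}}\|_{p_0}\to0$ as $\Lambda\to\infty$, uniformly in $t$. The bracket can then be made negative for every $p$.

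\medskip
\noindent\emph{Step 2: time derivatives.} We work with \eqref{unnorm} on time intervals of a fixed length, on which $v$ is comparable to $1$. All bounds below hold away from the left endpoint, uniformly in the interval. Let $y_j=\pa_\tau^jv$ and $b=Nv^{N-1}$, so that
\be\label{yj}
\pa_\tau^{j+1}(v^N)+Py_j=0 .
\ee
We claim that every $y_j$ is bounded in $L^\infty_\tau L^p$ for all $p<\infty$. For $j=1$ this is Step 1.

Let $j\ge2$ and assume the claim for smaller indices. By \eqref{yj}, $b\,\pa_\tau y_{j-1}+Py_{j-1}$ is bounded in $L^\infty_\tau L^2$. Let $\eta(\tau)$ be a cut-off. Testing with $\eta^2y_{j-1}$ and then with $\eta^2y_j$, we bound $y_j$ in $L^2_\tau L^2$.

Next, $b\,\pa_\tau y_j+Py_j=c_jy_j+F_j$, where $c_j$, $F_j$ and $b_\tau$ are bounded in $L^\infty_\tau L^p$ for all $p$. Test with $\eta^2|y_j|^{p-2}y_j$, where $p\ge2$. By \eqref{form}, \eqref{SV} and the Sobolev and H\"older inequalities,
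\[
\sup_\tau\int\eta^2|y_j|^p+\int\eta^2\big\||y_j|^{p/2}\big\|_q^2\,d\tau\le C+C\iint_{\mathrm{supp}\,\eta}|y_j|^p .
\]
On the set where $\eta=1$, the left side controls the space-time $L^{p(1+\theta)}$ norm of $y_j$. Iterating proves the claim.

\medskip
\noindent\emph{Step 3: space derivatives.} By \eqref{yj} and elliptic $L^p$ estimates, all $y_j$, $j\ge0$, are bounded in $C^\sigma(M)$. If all of them are bounded in the H\"older--Zygmund space $C^\beta(M)$, then \eqref{yj} bounds all of them in $C^{\beta+2\sigma}(M)$. The lemma follows by induction.
\end{proof}

\subsection{Long time existence and convergence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the maximal time of existence were finite, Lemmas \ref{lem:bounds} and \ref{lem:smooth} would give a smooth positive limit at that time, and the solution could be continued. So the flow is global. Let $r_\infty=\lim r(t)$. By \eqref{mono}, $\int_0^\infty I\,dt<\infty$. If $u$ is bounded, then $I'$ is bounded by the two lemmas, and so $I\to0$. Thus:
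\be\label{subconv}
\text{if $u$ is bounded, then $\{u(t)\}$ is precompact in $C^\infty$, and its limit points solve } Pu=r_\infty u^N .
\ee

\noindent\emph{Case 1: $Q>0$ and \eqref{ric} holds.} Here $r_\infty>0$. The function $\tilde u=r^{1/(N-1)}u$ is bounded in $H^\sigma$, and
\[
J(\tilde u)=\frac\theta2r^{1/\theta},\qquad\|P\tilde u-\tilde u^N\|_*\le C\|(R-r)u^N\|_{q/N}\le CI^{1/2}.
\]
We claim that for some $\delta\in(0,1)$ and all large $t$,
\be\label{lojflow}
r(t)-r_\infty\le I(t)^{(1+\delta)/2}.
\ee
Otherwise there are $t_\nu\to\infty$ with $r(t_\nu)-r_\infty>I(t_\nu)^{(1+1/\nu)/2}$, and so $I(t_\nu)\to0$. Proposition \ref{prop:loj} gives $r(t_\nu)-r_\infty\le CI(t_\nu)^{(1+\delta')/2}$ along a subsequence, with a fixed $\delta'>0$. This is a contradiction for large $\nu$.

If $r=r_\infty$ at some time, the flow is stationary from then on. Otherwise \eqref{mono} and \eqref{lojflow} give
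\[
-\frac d{dt}(r-r_\infty)^{\delta/(1+\delta)}\ge cI^{1/2}=c'\|\pa_tu^{q/2}\|_2 .
\]
Hence $u(t)^{q/2}$ converges in $L^2$, and $\{u(t)^q\}$ is uniformly integrable. By Lemma \ref{lem:bounds}, $u$ is bounded. By \eqref{subconv}, it converges smoothly to a metric of constant $\sigma$-curvature.

\medskip
\noindent\emph{Case 2: $Q<0$ or $Q\equiv0$.} Apply \eqref{point} to \eqref{unnorm} at maximum and minimum points. This gives
\[
\max v^{N-1}\le C+c_1\tau,\qquad\min v^{N-1}\ge C^{-1}+c_2\tau,
\]
where $c_1,c_2>0$ if $Q<0$, and $c_1=c_2=0$ if $Q\equiv0$. So $\max u/\min u$ is bounded, and \eqref{subconv} applies.

Integrating the limit equation shows that $r_\infty\le0$. Take one limit point as the background metric, so that $Q\equiv r_\infty$, and let $u$ be another. If $r_\infty<0$, then \eqref{point} gives $\max u\le1$. If $r_\infty=0$, it shows that $u$ is constant. As the two metrics have the same volume, $u\equiv1$. So the limit point is unique.
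\end{proof}

\section{A positive mass theorem}\label{sec:mass}

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Let $p=(x,\va)$. By \eqref{defect}, $U_p^N-PU_p$ is a nonnegative measure whose total mass is a fixed positive multiple of $\int_X\E1\,d\omega_p$. Since $G\ge c$,
\be\label{mass1}
G(U_p^N)\ge U_p+c\int_X\E1\,d\omega_p\qquad\text{on }M .
\ee
Let $\kappa_1=\int_{\R^n}U^N$. By Proposition \ref{prop:U}, $\va^{-a}G(U_p^N)(y)\to\kappa_1G(x,y)$ for $y\neq x$. Letting $|\xi|\to\infty$ in $U=(-\Delta)^{-\sigma}U^N$, we find $\kappa_1c_{n,\sigma}=2^a\kappa$.

Since $g_+$ is Einstein and $g_0$ is flat near $x$, we have $g_\rho=|dy|^2+O(\rho^n)$ there \cite{FG}. For $\va\le|y|$, join $p$ to the boundary point $y$ by the geodesic of the metric $\rho^{-2}(d\rho^2+|dy|^2)$. This is a circular arc of radius at most $|y|$. Its lengths in the two metrics differ by $O(\int\rho^n\,dt)=O(|y|^n)$. Hence
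\[
h_p(y)\le\log\frac{\va^2+|y|^2}\va+C|y|^n,\qquad\liminf_{\va\to0}\va^{-a}U_p(y)\ge2^a\kappa|y|^{-2a}-C|y|^{2\sigma}.
\]
Divide \eqref{mass1} by $\kappa_1\va^a$, and let $\va\to0$ and then $y\to0$. We obtain
\[
A(x)\ge c\limsup_{\va\to0}\va^{-a}\int_X\E1\,d\omega_p\ge0 .
\]

Suppose that $A(x)=0$. Since $\E1>0$, we get $\va^{-a}\omega_p\to0$ locally in $X$. Along a subsequence, $\ell_p+\log\va$ converges locally uniformly to a Busemann function $b$, and $\va^{-a}W_p\to2^a\kappa e^{-ab}$. Therefore $Le^{-ab}=0$. So $b$ is smooth, $|\nabla b|=1$ and $\Delta b=a+s=n$.

The rest is a standard splitting argument. Bochner's formula gives $|\nabla^2b|^2=n$, which forces $\nabla^2b=g_+-db\otimes db$. Thus $X=\R\times\Sigma$ with $\Sigma$ complete, and $g_+=db^2+e^{2b}g_\Sigma$. A conformally compact manifold has bounded curvature and positive injectivity radius. Letting $b\to-\infty$, the first property shows that $\Sigma$ is flat, and the second that $\Sigma=\R^n$. Hence $X=\Hy$.
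\end{proof}

\section{Flows which do not converge}\label{sec:sharp}

\subsection{Singularities in finite time}

In this subsection \eqref{H} is not assumed. The operator $P$ is still self-adjoint and elliptic with positive principal symbol, and \eqref{mono} and \eqref{unnorm} remain valid.

\begin{lem}\label{lem:sign}
Suppose that $\int\varphi P\psi>0$ for some smooth $\varphi,\psi\ge0$ with disjoint supports. Then \eqref{flow} has no global smooth positive solution for some smooth positive initial value.
\end{lem}

\begin{proof}
Normalize $\|\varphi\|_q=1$. Suppose that there are global solutions $u_j$ with initial values $(\varphi+1/j)/\|\varphi+1/j\|_q$. By \eqref{mono} and G\aa rding's inequality, $u_j$ is bounded in $H^\sigma$ and $\pa_tu_j^N$ is bounded in $H^{-\sigma}$, uniformly in $j$ and $t$. Hence
\[
\|u_j(t)-u_j(0)\|_q^q\le\int\big(u_j(t)^N-u_j(0)^N\big)\big(u_j(t)-u_j(0)\big)\le Ct .
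\]
So there are $t_0,c>0$ such that, for $t\le t_0$ and $j$ large,
\[
\frac d{dt}\int u_j^N\psi=-\int u_jP\psi+r\int u_j^N\psi\le-c .
\]
Since $\int u_j(0)^N\psi\to0$, this contradicts $u_j(t_0)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
For $1<\sigma<2$, the kernel of $P$ on $\Sn$ is, off the diagonal,
\[
\frac{2^{2\sigma}\Gamma(s)}{\pi^{n/2}\Gamma(-\sigma)}|\xi-\zeta|^{-n-2\sigma}>0 .
\]
So Lemma \ref{lem:sign} applies.

Now let $2\le\sigma<n/2$. We adapt the criterion for the invariance of a convex set under a gradient flow; see \cite{Ba}. Here $P$ is positive definite, $G=P^{-1}$ has the kernel $c_{n,\sigma}|\xi-\zeta|^{2\sigma-n}$, and $\|z\|_*^2=\int zGz$.

Let $\mu$ be the surface measure on the equator $\{\xi_{n+1}=0\}$. Since $\sigma>3/2$, we have $G\mu\in C^2(\Sn)$, and in particular $\mu\in H^{-\sigma}$. By symmetry, $G\mu$ equals a constant $c_0$ on the equator and its gradient vanishes there. So for large $\Lambda$ the function $\psi=G\mu-c_0+\Lambda\xi_{n+1}^2$ is nonnegative and vanishes on the equator. The function $y=P(c_0-\Lambda\xi_{n+1}^2)$ is smooth, and $G(\mu-y)=\psi$. Thus for every $z\ge0$ in $L^{q/N}$,
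\be\label{proj}
\|z-y\|_*^2=\|z-\mu\|_*^2+2\int\psi z+\|\mu-y\|_*^2\ge\|z-\mu\|_*^2+\|\mu-y\|_*^2 .
\ee

Suppose that all solutions of \eqref{flow} are global. As $r\ge c>0$, \eqref{unnorm} then gives, for every smooth positive initial value, a positive solution $z=v^N$ which lives until it tends to zero in $L^{q/N}$. Extend it by zero afterwards. The convex functional $\mathcal F(z)=\frac Nq\int|z|^{q/N}$ is nonincreasing along this solution, and
\[
\frac12\frac d{d\tau}\|z-y\|_*^2=\int v(y-z)\le\mathcal F(y)-\mathcal F(z).
\]
Integrating and using \eqref{proj}, we get
\[
\frac12\|z(\tau)-\mu\|_*^2+\tau\mathcal F(z(\tau))\le\tau\mathcal F(y)+\frac12\|z(0)-y\|_*^2-\frac12\|\mu-y\|_*^2 .
\]
Fix $\tau>0$, and let $z(0)\to\mu$ in $H^{-\sigma}$ through smooth positive functions. A weak limit $z_\tau$ of $z(\tau)$ satisfies $\mathcal F(z_\tau)\le\mathcal F(y)$ and $\|z_\tau-\mu\|_*^2\le2\tau\mathcal F(y)$. Letting $\tau\to0$, we conclude that $\mu\in L^{q/N}(\Sn)$, which is false.
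\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Let $\Sigma$ be a closed hyperbolic $4$-manifold, $X=\R\times\Sigma$ and $g_+=d\ell^2+\cosh^2\!\ell\;g_\Sigma$. This metric is hyperbolic and conformally compact, with $\rho=2e^{-|\ell|}$. The positive $L^2$ eigenfunction $\cosh^{-3}\ell$ shows that $\lambda_1=3$. The operator $P$ is defined unless $4-\sigma^2$ is one of the finitely many eigenvalues of $-\Delta_{g_+}$.

A computation shows that
\[
W=e^{\sigma\ell}\,(\tanh\ell-\sigma)\cosh^{-2}\ell
\]
solves $LW=0$. It is asymptotic to a positive multiple of $\rho^a$ as $\ell\to+\infty$, and to a negative multiple of $\rho^s$ as $\ell\to-\infty$. So $W=\E\psi$, where $\psi$ is a positive constant on one component of $M$ and zero on the other. On the latter component $P\psi>0$, because $d_\sigma<0$. Now apply Lemma \ref{lem:sign}.
\end{proof}

\subsection{Blow-up at infinite time}

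\begin{proof}[Proof of Theorem \ref{thm:sharp}(iii)]
Use polar coordinates $(\ell,\xi)$ on $\Hy$, and let $\Delta$ be the hyperbolic Laplacian. For any $\tau\in(0,1)$, put
\[
\psi=1-\tau\cosh^{-n}\ell,\qquad g_+=\psi^{4/(n-1)}g_{\Hy}.
\]
Then $LW=0$ if and only if $(-\Delta-as+\mathcal V)(\psi W)=0$, where
\[
\mathcal V=\frac{\Delta\psi}\psi+as\big(1-\psi^{4/(n-1)}\big),\qquad\Delta\psi=\tau n(n+1)\cosh^{-n-2}\ell .
\]
The potential $\mathcal V$ is positive, strictly decreasing in $\ell$, and $O(e^{-n\ell})$. Since $\mathcal V>0$ and $\psi=1+O(\rho^2)$, condition \eqref{H} holds. Moreover $\psi\E f$ has an expansion \eqref{ext} in $\rho=2e^{-\ell}$ with the same boundary values as $\E f$.

Take $g_0=g_{\Sn}$, and let $P_0$ be the operator of $\Hy$. Formula \eqref{green} on $\Hy$, with $W=\psi\E1$ and $f=1$, shows that the constant $Q=P1$ is greater than $P_01$.

Let $u(0)$ be the multiple of $(1-\beta\xi_{n+1})^{-a}$ with unit volume. It is the conformal factor of a round metric, and it tends weakly to zero in $H^\sigma$ as $\beta\uparrow1$. As $P-P_0$ has order less than $2\sigma$, we get $r(0)\to|\Sn|^\theta P_01$. Fix $\beta<1$ so close to $1$ that
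\be\label{low}
r(0)<|\Sn|^\theta Q .
\ee
The right side is the value of $r$ for the constant function of unit volume.

Let $e$ be a unit vector with $e_{n+1}>0$. Let $u^e$ be the reflection of $u$ in $e^\perp$, and $w=u-u^e$. Initially $w\ge0$ on $S_e=\{\xi\cdot e>0\}$. We claim that this persists, as in \cite[Section 2]{JX}. Suppose that $w(t)$ has a negative minimum $-\mu$ over $S_e$ at $\xi$. Lemma \ref{lem:mp} gives $\E(w+\mu)\ge0$ in the half-space over $S_e$. By \eqref{ext}, $P(w+\mu)(\xi)\le0$, that is, $Pw(\xi)\le Qw(\xi)$. Also $\pa_t(bw)=-Pw+rbw$ for a smooth positive function $b$. The claim follows by considering the minimum of $e^{-Ct}w$ on bounded time intervals.

Suppose now that $u$ is bounded, and let $u_\infty$ be a limit point as in \eqref{subconv}. Put $W=\psi\E u_\infty$. By Lemma \ref{lem:mp}, $W\ge W^e>0$ in the half-space over $S_e$. The vector field
\[
Z=(\xi\cdot e)\pa_\ell+\coth\ell\;\nabla_{\Sn}(\xi\cdot e)
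\]
is a Killing field of $\Hy$. Hence $(-\Delta-as+\mathcal V)ZW=-(Z\mathcal V)W$. The function $ZW$ has an expansion \eqref{ext} with boundary values $D_au_\infty$ and $d_\sigma^{-1}D_sPu_\infty$, where
\[
D_bf=\nabla(\xi\cdot e)\cdot\nabla f-b\,(\xi\cdot e)f .
\]
Green's identity for $W$ and $ZW$ gives the Kazdan--Warner type formula
\[
\int_{\Hy}\mathcal V'(\ell)\,(\xi\cdot e)\,W^2=c\int_{\Sn}\big(u_\infty D_sPu_\infty-Pu_\infty\,D_au_\infty\big).
\]
The right side vanishes. Indeed, $Pu_\infty=r_\infty u_\infty^N$, the adjoint of $D_s$ is $-D_a$, and $\int u_\infty^ND_au_\infty=(\frac nq-a)\int(\xi\cdot e)u_\infty^q=0$.

Since $\mathcal V'<0$, we conclude that $W=W^e$. This holds for every $e$ with $e_{n+1}>0$, so $u_\infty$ is constant. Then $r_\infty=|\Sn|^\theta Q$, which contradicts \eqref{low} and \eqref{mono}. Hence $u$ is unbounded. It is global by Theorem \ref{thm:main}.
\end{proof}

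\appendix

\section{A \L ojasiewicz--Simon inequality}\label{app}

The argument below is that of Simon \cite{S}. We include it because we need the $L^1$ norm in the main term.

\begin{lem}\label{lem:simon}
Let $u_\infty$ be a smooth positive solution of $Pu_\infty=u_\infty^N$. There are $\delta\in(0,1]$ and $C>0$ such that, if $\bar u$ is close to $u_\infty$ in $C^0(M)$ and $e=P\bar u-\bar u^N\in L^2(M)$, then
\[
|J(\bar u)-J(u_\infty)|\le C\big(\|e\|_1^{1+\delta}+\|e\|_2^2\big).
\]
\end{lem}

\begin{proof}
Let $\Pi$ be the $L^2$ projection onto the finite dimensional kernel $\mathcal K$ of $P-Nu_\infty^{N-1}$. The operator $\mathcal A=P-Nu_\infty^{N-1}+\Pi$ is invertible. Its inverse has order $-2\sigma$, so it is bounded on $L^1$, $L^2$ and $C^0$. Apply $\mathcal A^{-1}$ to the equation
\[
Pv-v^N+\Pi(v-u_\infty)=\zeta .
\]
The analytic inverse function theorem in $C^0$ then gives a solution $v_\zeta$ near $u_\infty$, depending analytically on small $\zeta\in\mathcal K$. The function $j(\zeta)=J(v_\zeta)$ is analytic, and $|\nabla j(\zeta)|\le C\|Pv_\zeta-v_\zeta^N\|_1$. The classical \L ojasiewicz inequality gives
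\[
|J(v_\zeta)-J(u_\infty)|\le C\|Pv_\zeta-v_\zeta^N\|_1^{1+\delta}.
\]

Take $\zeta=\Pi(\bar u-u_\infty)$ and $h=\bar u-v_\zeta$. Then $Pv_\zeta-v_\zeta^N=\Pi h$, and $\mathcal Ah=e+bh$ with $\|b\|_\infty$ small. Hence $\|h\|_p\le C\|e\|_p$ for $p=1,2$, and $\|\Pi h\|_1\le C\|e\|_1$. Finally,
\[
J(\bar u)-J(v_\zeta)=\frac12\int(e+\Pi h)h+O(\|h\|_2^2)=O(\|e\|_2^2).\qedhere
\]
\end{proof}

\end{document}
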